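\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmI}{Theorem}
\renewcommand{\thethmI}{\Roman{thmI}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\sD}{\mathcal D}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\sV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}
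\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\tAt}{\widetilde{\At}}

\begin{document}
\title[Multipliers of regular automorphisms]{Multiplier rigidity for regular polynomial automorphisms of $\C^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how far the periodic points of a polynomial automorphism of $\C^k$ determine its conjugacy class. We show that a regular automorphism of given degree is determined by its multipliers up to finitely many conjugacy classes. We also show that it is conjugate to a map defined over the algebraic closure of the field generated by its multipliers. This is an analogue of McMullen's theorem with no exceptional family. It carries the multiplier rigidity of Cantat--Dujardin \cite{CD26} from the plane to every dimension.
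\end{abstract}
\maketitle

\section*{Introduction}

Let $f$ be a self-map of a smooth complex variety, and let $x$ be a fixed point of $f^n$. The eigenvalues of $Df^n(x)$ are called \emph{multipliers} of $f$. They are unchanged by conjugation, and one may ask how much of $f$ they remember. For the projective line the answer is classical \cite{McM87}.

\begin{thm}[McMullen]
Apart from the flexible Latt\`es maps, a rational function of degree $d\geq2$ is determined by its multipliers up to finitely many conjugacy classes.
\end{thm}

Cantat and Dujardin \cite{CD26} proved the corresponding statement for H\'enon maps of $\C^2$. In higher dimension the role of H\'enon maps is played by Sibony's regular automorphisms \cite{Sib99}, also called H\'enon--Sibony maps. A polynomial automorphism $f$ of $\C^k$ of degree at least $2$ is \emph{regular} if the indeterminacy loci of $f$ and $f^{-1}$ in $\PP^k$ are disjoint. This paper settles the multiplier rigidity problem for these maps. Put
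\[
\Tr_n(f)\coloneqq\{\tr Df^n(x)\mid f^n(x)=x\}.
\]
This is a finite subset of $\C$.

\begin{thmI}[cf.~Theorem \ref{finiteness}]\label{ThmI}
Let $f$ be a regular automorphism of $\C^k$, $k\geq 2$. The regular automorphisms $g$ with $\deg g=\deg f$ and $\Tr_n(g)=\Tr_n(f)$ for all $n\geq1$ lie in finitely many conjugacy classes of $\Aut(\C^k)$.
\end{thmI}

For a H\'enon map of $\C^2$ this recovers the finiteness theorem of \cite{CD26} for the full multiplier spectrum. To our knowledge it is new for every $k\geq3$. No genericity is assumed, so products and skew products are included.

\begin{thmI}[cf.~Theorem \ref{field of definition}]\label{ThmII}
Let $f$ be a regular automorphism of $\C^k$, and let $L_f\subseteq\C$ be the field generated by the multipliers of its saddle points. Then $f$ is conjugate in $\Aut(\C^k)$ to a regular automorphism whose coefficients are algebraic over $L_f$.
\end{thmI}

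In particular, $f$ has a model over $\bar\Q$ if and only if its multipliers are algebraic.

\medskip
\textbf{Methodology.}
We use the periodic points to control the Galois groups of linear difference equations over $f$. What has to be excluded is visible in the non-regular maps $(x,y,w)\mapsto(h(x,y),2w+q(x,y))$, where $h$ is a H\'enon map. These are affine in one direction, and their multipliers do not depend on $q$.
\begin{itemize}
\item In \S\ref{s:density} we show, by means of an auxiliary polynomial, that the return matrices at periodic points are Zariski dense in the Galois group.
\item In \S\ref{s:fields} we show that a regular automorphism has no affine direction, in a strong sense: every invariant vector field on a Galois torsor is vertical. The proof reduces modulo $p$, shows that a $p$-curvature vanishes, and applies the product formula.
\item In \S\ref{s:rigidity} we use the density theorem to show that a non-trivial deformation with constant multipliers would produce such a direction.
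\end{itemize}
The only analytic input from dynamics is the count of saddle points by Dinh--Sibony. The argument gives no explicit bound for the number of classes in Theorem~\ref{ThmI}.

\medskip
\textbf{Existing literature.}
The closest work is \cite{CD26}. It treats H\'enon maps of the plane and their compositions with prescribed multidegree and multi-Jacobian. Its method rests on Lyapunov exponents in degenerating families, and it also applies when only the unstable multipliers are given, a case we do not address. Gauthier--Taflin--Vigny \cite{GTV} proved generic finiteness for endomorphisms of $\PP^k$. Vigny \cite{Vig26} studied the rigidity of Julia sets of regular automorphisms.

Ji--Xie \cite{JX23} brought Liv\v sic-type arguments to multiplier rigidity on $\PP^1$. Theorem~\ref{density} below is an algebraic counterpart of the Liv\v sic theorem for matrix cocycles \cite{Kal11}. Its proof is in the spirit of Stepanov's method \cite{Bom74}. Our degree estimates are relatives of the height inequality in \cite{Kaw13} and of Xie's recursive inequalities \cite{Xie24}. The use of Galois groups of jets to detect invariant geometric structures is due to Malgrange \cite{Mal01} and, for rational maps, to Casale \cite{Cas06}. The passage from vanishing $p$-curvature to small denominators comes from the theory of $G$-functions \cite{And89}. Lemma~\ref{rank one element} adapts the finite type criteria of Guillemin--Quillen--Sternberg \cite{GQS70} and Tanaka \cite{Tan70}.

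\section*{Notation and Conventions}
\begin{enumerate}[label=(\arabic*)]
\item Throughout, $f$ is a regular automorphism of $\C^k$ with coordinates $z=(z_1,\dots,z_k)$, and $d_\pm\coloneqq\deg f^{\pm1}$. Regularity means that $d_\pm\geq2$ and that the top degree parts of $f$ and $f^{-1}$ have no common zero other than $0$. This makes sense over any algebraically closed field. It is an open condition on pairs $(f,f^{-1})$ of given degrees.
\item We write $K\coloneqq\C(z)$ and $\sigma(a)\coloneqq a\circ f$. The space of $\C$-linear derivations of $K$ is denoted by $T$.
\item For a matrix valued function $A$ we put $A_n(x)\coloneqq A(f^{n-1}x)\cdots A(fx)A(x)$.
\item The only property of a \emph{saddle point} that we use is that none of its multipliers has modulus $1$.
\end{enumerate}

\section{Preliminaries}

\subsection{Regular automorphisms}
We need the following facts. For (1) see \cite[Ch.~2]{Sib99}, and for (2) see \cite[Thm.~1.1]{DS16}.

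\begin{thm}[Sibony, Dinh--Sibony]\label{DS}\leavevmode
\begin{enumerate}[label={\rm(\arabic*)}]
\item There is an integer $1\leq s\leq k-1$ with $d_+^s=d_-^{k-s}\eqqcolon\Delta$. Each $f^n$, $n\geq1$, is regular of degrees $d_\pm^n$ and has finitely many fixed points.
\item The number of saddle points fixed by $f^n$ is $(1+o(1))\Delta^n$.
\end{enumerate}
\end{thm}

\subsection{Degree estimates}
Up to Corollary~\ref{bounded degree}, the base field $\kappa$ may be any algebraically closed field. We only assume that $f$ is regular and that $d_+^s=d_-^{k-s}$.

Let $v$ be a real valuation, trivial on $\kappa$, of an extension of $\kappa$. Let $x$ be a point of $\A^k$ over this extension, and let $h_l\geq0$ be the largest pole order of a coordinate of $f^l(x)$. Then $h_{l\pm1}\leq d_\pm h_l$, and by regularity equality holds for at least one sign. If $h_{l+1}=d_+h_l>0$, then equality at the index $l+1$ cannot hold for the minus sign. So $h_{l+2}=d_+h_{l+1}$, and so on. The same applies backwards. Therefore
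\begin{equation}\label{poles}
h_l\leq\max\big(d_-^{\,a-l}h_a,\ d_+^{\,l-b}h_b\big)\qquad(a\leq l\leq b).
\end{equation}

\begin{lem}\label{no linear model}
Let $\psi\colon\A^r\to\A^k$ be a polynomial map with $f^n\circ\psi=\psi\circ\Lambda$ for some $n\geq1$ and $\Lambda\in\GL_r(\kappa)$. Then $\psi$ is constant.
\end{lem}
\begin{proof}
Take $v=-\deg$ and $x=\psi$. Then $h_{-n}=h_0=h_n$, so $h_0=0$ by \eqref{poles}.
\end{proof}

Given a finite range of integers $l$, let $X$ be a normal projective compactification of $\A^k$ on which these $f^l$ extend to morphisms $X\to\PP^k$. Let $H_l$ be the pullback under $f^l$ of the hyperplane at infinity. It is effective and base point free. We have $H_{l\pm1}\leq d_\pm H_l$, and \eqref{poles} gives
\begin{equation}\label{convexity}
H_l\leq d_-^{\,a-l}H_a+d_+^{\,l-b}H_b\quad(a\leq l\leq b),\qquad\text{so}\qquad\sum_{l=a}^bH_l\leq2(H_a+H_b).
\end{equation}
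Since the $H_l$ are nef, we also get
\begin{equation}\label{mixed degrees}
H_{l+n}^a\cdot H_l^{k-a}\leq\min\big(d_+^{na},d_-^{n(k-a)}\big)\leq\Delta^n,\qquad (H_l+H_{l+n})^k\leq2^k\Delta^n.
\end{equation}
For a non-negative real combination $H$ of the $H_l$, write $Q\preceq H$ if the polar divisor of the polynomial $Q$ is at most $H$. Suppose that $0\neq Q\preceq H$, and let $Y$ be the closure in $X$ of the zero divisor of $Q$ in $\A^k$. Then $Y\cdot\Pi\leq H\cdot\Pi$ for every product $\Pi$ of $k-1$ nef divisors.

\begin{lem}\label{degree inequality}
For every non-zero polynomial $Q$ and every $n\geq1$,
\[
\deg Q\leq2^{k-1}\max\big(d_+^{-n}\deg(Q\circ f^n),\ d_-^{-n}\deg(Q\circ f^{-n})\big).
\]
\end{lem}
\begin{proof}
Put $m_\pm\coloneqq\deg(Q\circ f^{\pm n})$, so that $Q\preceq m_+H_{-n}$ and $Q\preceq m_-H_n$. No component of $Y$ lies at infinity, so \eqref{convexity} gives
\[
\deg Q=Y\cdot H_0^{k-1}\leq\sum_{a+b=k-1}\binom{k-1}{a}d_+^{-na}d_-^{-nb}\;Y\cdot H_n^aH_{-n}^b .
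\]
If $a<s$, then $b\geq k-s$ and $d_+^a/d_-^b\leq1/d_+$. Also $Y\cdot H_n^aH_{-n}^b\leq m_+H_n^aH_{-n}^{b+1}\leq m_+d_+^{2na}$. So the term is at most $\binom{k-1}{a}m_+d_+^{-n}$. If $a\geq s$, then $b<k-s$, and by symmetry the term is at most $\binom{k-1}{a}m_-d_-^{-n}$.
\end{proof}

\begin{cor}\label{bounded degree}\leavevmode
\begin{enumerate}[label={\rm(\arabic*)}]
\item No hypersurface of $\A^k$ is stable under an iterate of $f$.
\item If $\deg(Q\circ f^{\pm n})\leq d_\pm^n+O(1)$ for both signs, then $\deg Q\leq2^{k-1}$.
\item Let $A\in\GL_m(\kappa[z])$, and let $u\in\kappa[z]^m$ satisfy $u\circ f=cAu$ with $c\in\kappa^\times$. Then $\deg u$ is bounded in terms of $k$, $d_\pm$ and $\deg A^{\pm1}$ alone.
\end{enumerate}
\end{cor}
\begin{proof}
For (1) and (2), let $n\to\infty$ in Lemma~\ref{degree inequality}. In (3) we have $\deg(u\circ f^{\pm k})\leq\deg u+C$, where $C$ depends only on the stated quantities. The lemma with $n=k$ gives $\deg u\leq\frac12(\deg u+C)$.
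\end{proof}

We now return to $\kappa=\C$.

\begin{lem}\label{counting}\leavevmode
\begin{enumerate}[label={\rm(\arabic*)}]
\item If $0\neq Q\preceq\varepsilon(H_0+H_n)$, then $Q$ vanishes at no more than $2^k\varepsilon\Delta^n$ fixed points of $f^n$.
\item Let $U\subseteq\C^k$ be a non-empty Zariski open set. The number of saddle points fixed by $f^n$ whose whole orbit lies in $U$ is $(1+o(1))\Delta^n$.
\end{enumerate}
\end{lem}
\begin{proof}
The coordinates of $f^n(z)-z$ are $\preceq H_0+H_n$ and have finitely many common zeros. So $k-1$ general linear combinations of them cut out a finite subset of $\{Q=0\}$. By \cite[\S12.2]{Ful} it has at most $Y\cdot(H_0+H_n)^{k-1}\leq\varepsilon(H_0+H_n)^k$ points. This proves (1).

For (2), let $Q\neq0$ vanish outside $U$, and put $l=\lfloor n/2\rfloor$. By \eqref{convexity}, $Q\circ f^l\preceq2^{-l}\deg Q\,(H_0+H_n)$. Since $f^l$ permutes the fixed points of $f^n$, only $O(2^{-l}\Delta^n)$ of them lie outside $U$. Their orbits contain $O(n2^{-l}\Delta^n)$ points. Now use Theorem~\ref{DS}(2).
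\end{proof}

\subsection{Difference modules}
A \emph{module} is a finite dimensional $K$-vector space $M$ with a $\sigma$-semilinear bijection, again denoted by $\sigma$. In a basis we have $\sigma u=A^{-1}(u\circ f)$ with $A\in\GL_m(K)$. We call $M$ \emph{polynomial} if $A\in\GL_m(\C[z])$ for some basis. For example, $T$ is a polynomial module under conjugation by $\sigma$, with $A=Df$. A rank one submodule of a polynomial module is spanned by a vector $u$ with coprime polynomial entries, and then $\sigma u\in\C^\times u$.

By Corollary~\ref{bounded degree}(1), the fixed field of every $\sigma^n$, $n\geq1$, is $\C$. So Picard--Vessiot theory \cite[Ch.~1]{vdPS97} applies, and we state it in geometric terms. Let $\langle M\rangle$ be the category generated by $M$ under sums, tensor products, duals and subquotients.

\begin{thm}\label{PV}
There are an algebraic subgroup $G=G(M)\subseteq\GL_m(\C)$ and a right $G$-torsor $P_K\subseteq\GL_{m,K}$, stable under $F(x,h)\coloneqq(fx,A(x)h)$, with the following properties.
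\begin{enumerate}[label={\rm(\arabic*)}]
\item Forming associated bundles is a tensor equivalence from the representations of $G$ to $\langle M\rangle$. Its inverse $\omega$ sends a module to the space of $F$-invariant sections of its pullback to $P_K$.
\item The $F$-invariant rational functions on $P_K$ are constant.
\item If $P_K$ has $t$ irreducible components, then $F$ permutes them transitively, and each is the torsor attached to $M$ for the map $f^t$.
\end{enumerate}
\end{thm}

For $N,N'\in\langle M\rangle$, we have $N'\in\langle N\rangle$ if and only if the kernel of $G$ on $\omega(N)$ acts trivially on $\omega(N')$. If $M'$ is an iterated extension of objects of $\langle M\rangle$, then $G(M\oplus M')\to G(M)$ has unipotent kernel. Hence $G(M')$ is connected whenever $G(M)$ is.

\begin{lem}\label{connected}
Let $M$ be polynomial. After replacing $f$ by an iterate, $G$ is connected and $P_K$ extends to an $F$-stable principal $G$-bundle $P\subseteq U\times\GL_m$ over a non-empty open set $U$ with $f(U)=U$.
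\end{lem}
\begin{proof}
We may assume that $P_K$ is irreducible. It is given by a rational map $\phi\colon\C^k\dashrightarrow\GL_m/G$ with $\phi\circ f=A\phi$. The domain $U$ of $\phi$ is $f$-stable, and we put $P=\{(x,h)\mid hG=\phi(x)\}$. By Corollary~\ref{bounded degree}(1) the complement of $U$ has codimension at least $2$, so $U$ is simply connected. The connected \'etale cover $P/G^\circ\to U$ is therefore trivial.
\end{proof}

In this situation every $N\in\langle M\rangle$ becomes an $f$-equivariant vector bundle on $U$. Let $x\in U$ be fixed by $f^n$. A point $(x,h)\in P$ identifies the fibre $N(x)$ with $\omega(N)$, and the action of $f^n$ on $N(x)$ with that of $h^{-1}A_n(x)h\in G$. We call the conjugacy class of this element the \emph{return class} of $(x,n)$.

\subsection{Atiyah modules}
For a module $M$, let $\At(M)$ be the space of pairs $(\xi,\nabla)$, where $\xi\in T$ and $\nabla\colon M\to M$ is additive with $\nabla(au)=\xi(a)u+a\nabla u$. We call $\xi$ the \emph{symbol}. Conjugation by $\sigma$ makes
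\[
0\longrightarrow\End(M)\longrightarrow\At(M)\longrightarrow T\longrightarrow0
\]
an exact sequence of modules. The preimage of a submodule $E\subseteq T$ is denoted by $\At(M)|_E$. The $G$-invariant $\C$-derivations of $\sO(P_K)$ form a submodule $\At(P)\subseteq\At(M)$ which surjects onto $T$. Its pullback to the torsor is the tangent bundle of the total space. A connection on $M$ is \emph{invariant} if the corresponding section $T\to\At(M)$ commutes with $\sigma$.

\section{Density of the return classes}\label{s:density}

The idea of this section is the following. If all return classes lay in a proper subvariety, we could remove a fixed number of steps from both ends of every long periodic orbit. The resulting data satisfy an equation of unexpectedly small degree, and that equation has too many periodic solutions.

\begin{thm}\label{density}
Let $M$, $G$ and $P\to U$ be as in Lemma~\ref{connected}, and let $U'\subseteq U$ be a non-empty open set. The return classes of the saddle points whose orbits lie in $U'$ have Zariski dense union in $G$.
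\end{thm}
\begin{proof}
Suppose that the closure $\Sigma$ of this union is not $G$. Put $\gamma=\dim G$ and
\begin{align*}
\sG&\coloneqq\{(x,x',h'h^{-1})\mid(x,h),(x',h')\in P\}\subseteq\C^k\times\C^k\times\Mat_m,\\
W&\coloneqq\{(x,hgh^{-1})\mid(x,h)\in P,\ g\in\Sigma\}\subseteq\C^k\times\Mat_m .
\end{align*}
Then $\sG$ is irreducible of dimension $2k+\gamma$. Since $\Sigma$ is stable under conjugation, $\dim W\leq k+\gamma-1$. Let $\Gamma_n\coloneqq\{(x,f^nx,A_n(x))\mid x\in U\}\subseteq\sG$. By Theorem~\ref{PV}(2) and \cite[Thm.~4.1]{AC08}, a very general point of $P$ has a Zariski dense forward orbit. Hence a polynomial that does not vanish identically on $\sG$ is non-zero on $\Gamma_n$ for infinitely many $n\geq0$.

Let $N$ be large, and let $i,j$ be minimal with $d_-^i\geq N$ and $d_+^j\geq N$. Below, $C$ denotes varying constants independent of $N$ and $n$. We have $\Delta^{i+j}=(d_-^i)^{k-s}(d_+^j)^s\leq CN^k$. Consider the closed immersion
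\[
\iota(x,a)\coloneqq\big(f^ix,\ f^{-j}x,\ A_j(f^{-j}x)^{-1}\,a\,A_i(x)^{-1}\big).
\]
It maps $W$ into $\sG$. If $f^nx=x$ and $n\geq i+j$, then
\begin{equation}\label{truncation}
\iota(x,A_n(x))=\big(f^ix,\ f^{n-j}x,\ A_{n-i-j}(f^ix)\big).
\end{equation}

\medskip\noindent\textbf{The degree of $\iota(W)$.}
Let $W'$ be a component of $\overline W$, of dimension $w$. It is a component of the zero set of $k+m^2-w$ fixed polynomials. Add the pullbacks under $\iota$ of $w$ general affine functions. The resulting system has at least $\deg\iota(W')$ isolated solutions. The coordinates of $\iota$ have degree at most one in $a$. By \eqref{convexity} their coefficients are $\preceq C\sum_{l=-j}^iH_l\leq2C(H_{-j}+H_i)$. So all the equations are sections of $\sO(C(H_{-j}+H_i))\boxtimes\sO(C)$ on $X\times\PP^{m^2}$. By \cite[\S12.2]{Ful} and \eqref{mixed degrees},
\[
\deg\iota(W')\leq C(H_{-j}+H_i)^k\leq CN^k .
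\]

\medskip\noindent\textbf{The auxiliary polynomial.}
The polynomials of degree at most $e$ restrict to a space of dimension at least $\binom{e+2k+\gamma}{2k+\gamma}$ on $\sG$. On $\iota(W')$ this dimension is at most $\deg\iota(W')\binom{e+w}{w}$ by \cite{Cha89}. Since $w\leq k+\gamma-1$, there is a polynomial $R$ of degree $e\leq CN^{k/(k+1)}$ that vanishes on $\iota(W)$ but not on $\sG$. Put
\[
Q_n(x)\coloneqq R\big(f^ix,\ f^{n-j}x,\ A_{n-i-j}(f^ix)\big).
\]
Then $Q_n\neq0$ for infinitely many $n$. By \eqref{convexity},
\[
Q_n\preceq Ce\sum_{l=i}^{n-j}H_l\leq\frac{2Ce}{N}(H_0+H_n).
\]

\medskip\noindent\textbf{The contradiction.}
By \eqref{truncation}, $Q_n$ vanishes at every saddle point fixed by $f^n$ whose orbit lies in $U'$. Lemma~\ref{counting} now gives $(1+o(1))\Delta^n\leq CN^{-1/(k+1)}\Delta^n$ for infinitely many $n$. This is false when $N$ is large.
\end{proof}

\section{Invariant vector fields}\label{s:fields}

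The goal of this section is Theorem~\ref{vertical}. We first treat vector fields on $\C^k$ itself, then their reductions modulo $p$, and then vector fields on a torsor.

\subsection{The case of $\C^k$}

\begin{lem}\label{no line}
The module $T$ has no submodule of rank one. The same holds for every iterate of $f$.
\end{lem}
\begin{proof}
Iterates are regular, so it suffices to treat $f$. A rank one submodule gives a polynomial vector field $\xi\neq0$ with $f_*\xi=c\xi$ and $c\in\C^\times$. Choose a saddle point $x$, fixed by $f^n$, with $\xi(x)\neq0$. Then $c^n$ is a multiplier, so $|c|\neq1$.

For fixed $m$, the polynomial $(\xi^mz_i)\circ f^{\pm l}$ is proportional to $\xi^m(z_i\circ f^{\pm l})$, so it has degree at most $d_\pm^l+O(1)$. By Corollary~\ref{bounded degree}(2), $\deg\xi^mz_i\leq2^{k-1}$ for all $m$. Thus $\xi$ is locally finite, and its semisimple part $\xi_s$ also satisfies $f_*\xi_s=c\xi_s$.

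The flow of $\xi_s$ is Zariski dense in an algebraic torus acting on $\C^k$. The fixed locus of this torus has Euler characteristic $1$, so it is non-empty. The weights on the tangent space are constant along each of its components. Hence the eigenvalues of the linear parts of $\xi_s$ at its zeros form a non-empty finite set. This set is stable under multiplication by $c$, so it is $\{0\}$. The torus then acts trivially on the tangent space at a fixed point, and so $\xi_s=0$.

Thus $\xi$ is locally nilpotent, and $\psi(t)=\exp(t\xi)x$ is a non-constant polynomial map with $f^n\psi(t)=\psi(c^nt)$. This contradicts Lemma~\ref{no linear model}.
\end{proof}

\begin{lem}\label{no connection}
Let $M$ be a submodule of a polynomial module, and suppose that $M$ has an invariant integrable connection. Then every morphism of modules $M\to T$ is zero.
\end{lem}
\begin{proof}
Consider the irreducible hypersurfaces of $\C^k$ along which the connection is irregular or has non-trivial local monodromy. They are finite in number and permuted by $f$, so there are none. Since $\C^k$ is simply connected, the horizontal sections are single valued. They have moderate growth along the polar divisor \cite[Ch.~II]{Del70}, so they are meromorphic on $\C^k$.

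Let $A$ be the matrix of the ambient polynomial module, and let the columns of $Y$ be a basis of horizontal sections of $M$. Invariance gives $AY=(Y\circ f)B$ for a constant invertible matrix $B$. Outside an algebraic hypersurface, $Y$ is a holomorphic frame of $M$. At a fixed point $x$ of $f^n$ there, $f^n$ acts on $M(x)$ by $B^n$.

Pass to an iterate and apply Theorem~\ref{density} to $A\oplus B$. The representations attached to $M$ and to the constant module $B$ have the same character, so they have the same composition factors. Since $B$ is triangularizable, these have rank one. The image of $M$ in $T$ is therefore zero by Lemma~\ref{no line}.
\end{proof}

\subsection{Reduction modulo $p$}
Suppose that $f$ is defined over a number field $L\subseteq\C$. For almost all primes $\fp$ of $L$, the reduction of $f$ is regular of the same degrees. Let $p$ be the residue characteristic and put $K_\fp\coloneqq\bar\F_p(z)$.

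\begin{lem}\label{mod p}
Fix $r\geq1$. For all but finitely many $\fp$, the space of rational vector fields on $\A^k_{\bar\F_p}$ has no non-zero $\sigma$-stable $K_\fp^p$-subspace of dimension at most $r$.
\end{lem}
\begin{proof}
Let $\sV$ be such a subspace, with $p>r$. Then $M\coloneqq K_\fp\otimes_{K_\fp^p}\sV$ has an invariant integrable connection $\nabla$ whose space of horizontal sections is $\sV$. Let $J^iT$ be the module of $i$-jets of vector fields. Its coordinates are the partial derivatives of order at most $i$ of the components, and it is polynomial by the chain rule. Taking jets of the elements of $\sV$ defines morphisms $M\to J^iT$. Their kernels satisfy
\[
M_{i+1}=\{u\in M_i\mid\nabla_{\partial/\partial z_j}u\in M_i\text{ for all }j\},\qquad M_0\neq M.
\]
They decrease strictly until they become $\nabla$-stable. A $\nabla$-stable subspace is spanned by horizontal sections \cite[Thm.~5.1]{Kat70}, and $\sV\cap M_0=0$. Hence $M_{r-1}=0$.

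So $M$ is a submodule of $J^rT$. By Corollary~\ref{bounded degree}(3), applied to an exterior power of $J^rT$, its coprime Pl\"ucker coordinates have degree bounded independently of $\fp$. Choose $\dim M$ jet coordinates of order at most $r-1$ that form a basis of the dual of $M$. In the corresponding basis of $M$, the matrix of $M\to J^rT$ consists of ratios of Pl\"ucker coordinates, up to sign. The derivative of a jet coordinate of order at most $r-1$ is a jet coordinate of order at most $r$. So the matrices of $\nabla$ consist of such ratios too.

We have found a submodule of $J^rT$ with non-zero projection to $T$, together with an invariant integrable connection on it, all given by rational functions of bounded degree. The existence of such data is a finite Boolean combination of polynomial equations over $L$ in their coefficients. If it has solutions for infinitely many $\fp$, it has one over $\C$. This contradicts Lemma~\ref{no connection}.
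\end{proof}

\subsection{The general case}

\begin{thm}\label{vertical}
Let $M$ be a module with connected Galois group, and let $E\subseteq T$ be a submodule with $\At(M)|_E\in\langle M\rangle$. Then $E=0$.
\end{thm}
\begin{proof}
Suppose that $E\neq0$. Let $\fk$ be the Lie algebra of $F$-invariant $\C$-derivations of $\sO(P_K)$. It is $G$-stable and contains the algebra $\fg=\Lie G$ of fundamental vector fields. Since $\At(P)|_E\in\langle M\rangle$, the pullback of $\At(P)|_E$ to $P_K$ is spanned by elements of $\fk$. Thus $\fk\neq\fg$.

A minimal linear relation among elements of $\fk$ over the function field can be normalized to have invariant, hence constant, coefficients. So $\fk$ is finite dimensional, and a basis of $\fk$ is linearly independent at the generic point. The locus where it is dependent is $G$-stable. We may therefore extend $P_K$ to a principal bundle $\pi\colon P\to U$ over an affine open set, so that this basis is regular and independent at every point of $P$. The map $F$ is defined over a non-empty open subset of $U$.

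Put $\fg_0=\fg$ and $\fg_{i+1}=\{a\in\fg_i\mid[a,\fk]\subseteq\fg_i\}$. Since $\fg_{i+1}$ is the kernel of the action of $\fg_i$ on $\fk/\fg_i$, induction shows that each $\fg_i$ is the Lie algebra of a closed connected normal subgroup of $G$. The sequence stabilizes at an ideal $\Lie H$ of $\fk$. Replacing $(P,G,\fk)$ by $(P/H,G/H,\fk/\Lie H)$, we may assume that $\fg_i=0$ for large $i$.

\medskip\noindent\textbf{An entire map.}
By Lemma~\ref{counting}(2) there is a saddle point $x$, fixed by $f^n$, over whose orbit $P$ and $F$ are defined. Choose $y\in P$ above $x$ and write $F^ny=yg$. The map $y'\mapsto F^n(y')g^{-1}$ fixes $y$, covers $f^n$, and induces an automorphism $\Lambda$ of the Lie algebra $\fk$. Evaluation at $y$ embeds $\fk/\fg$ in the tangent space at $x$, and $\Lambda$ acts on it as $Df^n(x)$. Replacing $f$ by $f^{-1}$ if necessary, $\Lambda$ has an eigenvalue of modulus greater than $1$ on $\fk/\fg$.

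The data $(f,G,P,F,\fk,y,g)$ are defined over a finitely generated $\bar\Q$-subalgebra of $\C$. After localizing it, every specialization keeps the regularity of $f$, the principal bundle structure, the invariance and independence of $\fk$, and the vanishing of $\fg_i$. These are the only properties used below. The $\bar\Q$-points are dense in the complex topology, so we may also keep an eigenvalue of modulus greater than $1$ on $\fk/\fg$. Thus we may assume that everything is defined over a number field $L\subseteq\C$ containing the eigenvalues of $\Lambda$.

Let $\fk^+\not\subseteq\fg$ be the sum of the generalized eigenspaces of $\Lambda$ for the eigenvalues of modulus greater than $1$. Eigenvalues multiply under the bracket, so $(\operatorname{ad}\xi)^{\dim\fk}=0$ on $\fk$ for all $\xi\in\fk^+$. The map $\psi(\xi)\coloneqq\pi(\exp(\xi)y)$ is holomorphic and non-constant near $0\in\fk^+$, and
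\[
f^n\circ\psi=\psi\circ\Lambda .
\]
The formula $\psi=f^{nl}\circ\psi\circ\Lambda^{-l}$ extends it to an entire map $\fk^+\to\C^k$. We will show that $\psi$ is polynomial, contrary to Lemma~\ref{no linear model}.

\medskip\noindent\textbf{Vanishing of the $p$-curvature.}
We claim that for almost all $\fp$, every $\xi\in\fk^+\otimes\bar\F_p$ satisfies $\xi^p=0$ on the reduction of $P$. In this step we work over $\bar\F_p$.

Let $\fk'$ be the span of $\fk$ and of the $p$-th powers of its elements. It is a $G$-stable space of $F$-invariant vector fields. Jacobson's formula $(\xi+\eta)^p\equiv\xi^p+\eta^p\pmod\fk$ gives $\dim\fk'\leq2\dim\fk$. Let $\fz\subseteq\fk'$ be the subspace of fields commuting with $\fk$. For $\xi\in\fk^+$ and large $p$ we have $\operatorname{ad}(\xi^p)=(\operatorname{ad}\xi)^p=0$ on $\fk$, so $\xi^p\in\fz$. It suffices to show that $\fz=0$.

Since $\fg$ acts trivially on $\fz$, the matrix coefficients of this representation of $G$ are $p$-th powers. So the associated bundle $P\times^G\fz$ is the Frobenius pullback of another associated bundle, compatibly with $f$. Its horizontal rational sections form a $\sigma$-stable $K_\fp^p$-space of dimension $\dim\fz$, which spans the bundle. The map $d\pi\colon P\times^G\fz\to T$ commutes with $\sigma$, so it is zero for almost all $\fp$ by Lemma~\ref{mod p}.

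Thus every $\eta\in\fz$ is vertical, and we may view it as a function $a\colon P\to\fg$. For $\zeta\in\fk$, the equation $[\zeta,\eta]=0$ reads
\[
\zeta(a)+[\zeta,a]=0,
\]
where the last bracket is taken pointwise in $\fk$. If $a$ has values in $\fg_i$, then so does $\zeta(a)$, and hence $a$ has values in $\fg_{i+1}$. The formation of the $\fg_i$ commutes with reduction for almost all $\fp$. So $a=0$, and the claim follows.

\medskip\noindent\textbf{The product formula.}
Let $\xi_1,\dots,\xi_r$ be an $L$-basis of $\fk^+$, and put $\xi=\sum t_j\xi_j$ with indeterminates $t_j$. The part of degree $m$ of the $i$-th coordinate of $\psi$ is $(\xi^mz_i)(y)/m!$. Let $c_m\in L$ be any coefficient of this form.

For almost all $\fp$, the claim says that the operator $\xi^p$ is divisible by $\fp$ on an integral model of $P$. Then $\xi^m$ is divisible by $\fp^{\lfloor m/p\rfloor}$. Discarding the ramified primes, we get
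\[
\operatorname{ord}_\fp c_m\geq\lfloor m/p\rfloor-\operatorname{ord}_p(m!)\geq-\frac{m}{p(p-1)} .
\]
The series $\sum_p\frac{\log p}{p(p-1)}$ converges. At each of the finitely many remaining places $v$, Cauchy's existence theorem gives $|c_m|_v\leq C^m$. At the given complex place $|c_m|^{1/m}\to0$, uniformly over the coefficients, because $\psi$ is entire. By the product formula, all coefficients of large degree vanish. So $\psi$ is polynomial.
\end{proof}

\subsection{Invariant distributions}
In this subsection we assume that $G(T)$ is connected.

\begin{lem}\label{rank one element}
Let $E\subseteq T$ be a non-zero submodule, and let $\sD\subseteq T$ be the $K$-span of $E$ and its iterated brackets. Then $\Lie G(\sD)$ contains an endomorphism of $\omega(\sD)$ of rank one which does not vanish on $\omega(E)$.
\end{lem}
\begin{proof}
Suppose not. Let $\sJ_m$ be the module of $m$-jets of functions along the leaves of the foliation $\sD$. It is an iterated extension of symmetric powers of $\sD^\vee$, so $G_m\coloneqq G(\sJ_m)$ is connected, and $G_1=G(\sD)$. Take fibres at a very general point $x$ as the fibre functor, and let $\sL$ be the germ of the leaf through $x$. Multiplication of jets is a morphism of modules, so $G_m$ is a group of automorphisms of the algebra $\sO_{\sL,x}/\mathfrak m_x^{m+1}$. A bundle associated with the bundle of leafwise $m$-frames belongs to $\langle\sJ_m\rangle$, and $G_m$ acts on its fibre by changes of coordinates. The maps $G_{m+1}\to G_m$ are surjective with unipotent kernel, and $\mathfrak l\coloneqq\varprojlim\Lie G_m$ is a Lie algebra of formal vector fields on $\sL$.

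By Chevalley's theorem, $G_1$ is the stabilizer of a line in a tensor construction on $\omega(\sD)$. This line gives an $f$-stable line bundle $\ell$ in a tensor bundle of $\sD$. The leafwise jets of sections of $\ell$ form submodules of the jet modules of that tensor bundle. Their fibres at $x$ are thus stable under the $G_m$. Hence every $\xi\in\mathfrak l$ solves the linear first order system on $\sL$ which says that the Lie derivative along $\xi$ preserves $\ell$.

A covector $\zeta\neq0$ is characteristic for this system only if $v\otimes\zeta$ stabilizes the fibre of $\ell$ for some vector $v\neq0$. In a frame belonging to the torsor, this means that $v\otimes\zeta\in\Lie G_1$. By our assumption $\zeta$ vanishes on $E$. So the ideal of the characteristic variety of the system contains the symbols of the sections of $E$. This ideal is closed under the Poisson bracket \cite{Gab81}, so it contains the symbols of all vector fields on $\sL$. The characteristic variety is therefore contained in the zero section, and the space of formal solutions is finite dimensional.

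It follows that $G_{m+1}\to G_m$ is an isomorphism for some $m\geq1$. The module $\At(\sJ_m)|_\sD$ is associated with the bundle of leafwise $(m+1)$-frames, so it lies in $\langle\sJ_{m+1}\rangle=\langle\sJ_m\rangle$. This contradicts Theorem~\ref{vertical}.
\end{proof}

\begin{prop}\label{involutive}
Every irreducible submodule $E\subseteq T$ satisfies $[E,E]\subseteq E$.
\end{prop}
\begin{proof}
Let $\sD$ be as in Lemma~\ref{rank one element}, and let $\mathfrak a\subseteq\Lie G(\sD)$ be the ideal acting trivially on $\omega(\sD/E)$. The rank one element of the lemma preserves $\omega(E)$ and is non-zero on it. So its image lies in $\omega(E)$, and it belongs to $\mathfrak a$.

The image of $\Lie G(\sD)$ in $\End\omega(E)$ acts irreducibly, so it is reductive and the image of $\mathfrak a$ is a direct factor. Thus $\omega(E)=V_1\otimes V_2$, where $\mathfrak a$ acts irreducibly on $V_1$ and trivially on $V_2$. The rank one element forces $\dim V_2=1$. Hence $\omega(E)$ is a non-trivial irreducible representation of $\mathfrak a$.

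Suppose that $E_2\coloneqq E+K[E,E]$ is larger than $E$. The bracket gives morphisms
\[
\textstyle\bigwedge^2E\twoheadrightarrow E_2/E,\qquad E\otimes(E_2/E)\longrightarrow\sD/E_2,
\]
and $\mathfrak a$ acts trivially on both targets. By Schur's lemma, $E_2/E$ has rank one, the first map is a non-degenerate pairing, and the second map is zero. So $\sD=E_2$.

The module $\sD/E\cong\det\sD\otimes(\det E)^\vee$ has a generator that $\sigma$ multiplies by a constant, because $\det\sD$ and $\det E$ are rank one submodules of polynomial modules. So there is a linear form $\alpha$ on $\sD$ with kernel $E$ and $\sigma\alpha\in\C^\times\alpha$. Its leafwise differential $d\alpha$ is non-degenerate on $E$, and $\sD$ has odd rank. The kernel of $d\alpha$ on $\sD$ is then a rank one submodule of $T$. This contradicts Lemma~\ref{no line}.
\end{proof}

\section{Rigidity}\label{s:rigidity}

We view the generic member of a family as a single complex map, and a tangent direction of the family as a derivation of the field $\C$.

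\subsection{Lifting derivations}

\begin{thm}\label{lifting}
Let $\delta$ be a derivation of the field $\C$ that kills the multipliers of all saddle points of $f$. Then $\delta$ has a unique extension to a derivation $\tilde\delta$ of $\C[z]$ commuting with $\sigma$.
\end{thm}
\begin{proof}
Two such extensions differ by an invariant vector field, so uniqueness follows from Lemma~\ref{no line}. Uniqueness for $f^n$ shows that an extension commuting with $\sigma^n$ commutes with $\sigma$. We may therefore replace $f$ by an iterate and assume that $G(T)$ is connected. All the modules below then have connected Galois group. We may also assume that $\delta\neq0$.

Extend $\delta$ to $K$ by $\delta z_i=0$, and put $\tilde T\coloneqq T\oplus K\delta$. This is a Lie algebra of derivations of $K$. Under conjugation by $\sigma$ it is a polynomial module, and $\tilde T/T$ is trivial, with invariant generator $\delta$. Define $\tAt(M)$ like $\At(M)$, but with symbols in $\tilde T$.

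Let $\sF\subseteq\tilde T$ be a submodule of minimal rank that is not contained in $T$. If $\sF\cap T=0$, then $\sF$ contains an invariant element $\delta+\xi$ with $\xi\in T$. The poles of $\xi$ form an $f$-stable hypersurface, so $\xi$ is polynomial and we are done. Suppose instead that $\sF\cap T$ contains an irreducible submodule $E$. We will contradict Theorem~\ref{vertical}.

\medskip\noindent\textbf{Step 1: $\tAt(E)|_\sF\in\langle\sF\rangle$.}
Let $G$ be the Galois group of the polynomial module $T\oplus\tAt(T)$. Its category contains $\tilde T$, $\sF$, $E$ and the subquotient $\tAt(E)$ of $\tAt(T)$. Let $G'\subseteq G$ be the open set of elements without eigenvalue $1$ on $\omega(T)$. It contains the return classes of saddle points, so it is dense.

An element $g\in G'$ fixes a unique vector of $\omega(\tilde T)$ above $\delta\in\omega(\tilde T/T)$. Lift this vector to $e\in\omega(\tAt(E))$. Then $ge-e\in\End\omega(E)$, and we put
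\[
\Phi(g)\coloneqq\tr\big(g_E\circ(ge-e)\big),
\]
where $g_E$ is the action on $\omega(E)$. Changing the lift changes $ge-e$ by $g_Eug_E^{-1}-u$ for some endomorphism $u$, and this does not affect the trace. So $\Phi$ is a regular class function on $G'$.

We compute $\Phi$ on the return class of a saddle point $x$ fixed by $f^n$, whose orbit lies in a sufficiently small open set. The derivation $a\mapsto\delta(a(x))$ from $\sO_x$ to $\C$ is an $f^n$-invariant vector of the fibre $\tilde T(x)$ above $\delta$. It kills the maximal ideal. So its lifts to the fibre of $\tAt(E)$ are the additive maps $e\colon E(x)\to E(x)$ with $e(cu)=\delta(c)u+c\,e(u)$. Choose a basis of $E(x)$, let $b$ be the matrix of $Df^n(x)$ on $E(x)$, and let $e$ be $\delta$ applied to the coordinates. Then $beb^{-1}-e=-\delta(b)b^{-1}$, so the value of $\Phi$ is $-\delta(\tr b)$. This is zero, since $\tr b$ is a sum of multipliers. By Theorem~\ref{density}, $\Phi=0$.

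Let $S\subseteq G$ be a Levi subgroup. Choose an $S$-fixed vector $e\in\omega(\tAt(E)|_\sF)$ above $\delta$, with image $\bar e\in\omega(\sF)$. Let $N$ be the kernel of $G$ on $\omega(\sF)$, and let $u\in N$. For general $g\in S$, the element $gu$ lies in $G'$, fixes $\bar e$, and acts on $\omega(E)$ as $g_E$. Hence
\[
0=\Phi(gu)=\tr\big(g_E\circ(ue-e)\big).
\]
The group $S$ acts irreducibly on $\omega(E)$, so these $g_E$ span $\End\omega(E)$ by Burnside's theorem. Thus $ue=e$. Being normal, $N$ fixes the whole orbit $Ge$, and it also fixes $\End\omega(E)$. By minimality of $\sF$, the orbit $G\bar e$ spans $\omega(\sF)$. So $N$ acts trivially on $\omega(\tAt(E)|_\sF)$, as required.

\medskip\noindent\textbf{Step 2: $[E,\sF]\subseteq\sF$.}
By Proposition~\ref{involutive}, $[E,E]\subseteq E$. Put $M=\tilde T/E$. The bracket gives a morphism $E\to\Hom(\sF/E,\tilde T/\sF)$. If it is non-zero, it is injective, and $E\in\langle M\rangle$. The Bott connection $w\mapsto[w,\cdot\,]$ splits $\At(M)|_E$ as $\End(M)\oplus E$. So $\At(M)|_E\in\langle M\rangle$, which Theorem~\ref{vertical} forbids.

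\medskip\noindent\textbf{Step 3: $\At(\sF)|_E\in\langle\sF\rangle$.}
For $(v,\nabla)\in\tAt(E)|_\sF$ and $(w,\nabla')\in\At(\sF)|_E$, consider the torsion
\[
\nabla w-\nabla'v-[v,w].
\]
It lies in $\sF$ by Step 2, it is $K$-bilinear by the Leibniz rule, and it commutes with $\sigma$. Together with the symbol, it defines a morphism
\[
\At(\sF)|_E\longrightarrow E\oplus\Hom\big(\tAt(E)|_\sF,\ \sF\big).
\]
If $w=0$, the torsion is $-\nabla'v$, and $v$ ranges over all of $\sF$. So this morphism is injective. Its target lies in $\langle\sF\rangle$ by Step 1.

\medskip
Theorem~\ref{vertical}, applied to the module $\sF$, now gives $E=0$. This is the desired contradiction.
\end{proof}

\subsection{Integrating derivations}
Let $\mathcal R$ be the variety of pairs $(g,g^{-1})$, where $g$ is a regular automorphism of degrees $d_\pm$. It is defined over $\Q$.

\begin{prop}\label{generic triviality}
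Let $L\subseteq\C$ be an algebraically closed field containing the multipliers of the saddle points of $f$. Let $B\subseteq\mathcal R$ be the smallest closed subvariety defined over $L$ that contains $f$. Then the points of a dense open subset of $B_\C$ are conjugate to $f$ in $\Aut(\C^k)$.
\end{prop}
\begin{proof}
Among the coordinates of the point $f\in\mathcal R$, choose a transcendence basis $t_1,\dots,t_r$ over $L$ of the field they generate. Then $r=\dim B$. Complete it to a transcendence basis of $\C/L$, and let $\delta_j=\partial/\partial t_j$. These are commuting derivations of $\C$, which we extend to $\C[z]$ by $\delta_jz_i=0$. Let $\tilde\delta_j$ be the extensions given by Theorem~\ref{lifting}. They commute with each other by uniqueness.

For a fixed multi-index $\alpha$, the polynomial $(\tilde\delta^\alpha z_i)\circ f^{\pm n}=\tilde\delta^\alpha(z_i\circ f^{\pm n})$ has degree at most $d_\pm^n+O(1)$. By Corollary~\ref{bounded degree}(2), $\deg\tilde\delta^\alpha z_i\leq2^{k-1}$ for all $\alpha$. Consider the ring automorphisms
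\[
\tau\coloneqq\exp\Big(\sum u_j\delta_j\Big),\qquad\tilde\tau\coloneqq\exp\Big(\sum u_j\tilde\delta_j\Big),\qquad\theta\coloneqq\tilde\tau\tau^{-1}
\]
of $\C[z][[u_1,\dots,u_r]]$. The map $\theta$ is $\C[[u]]$-linear. Both $\theta(z_i)=\tilde\tau(z_i)$ and $\theta^{-1}(z_i)=\tau\tilde\tau^{-1}(z_i)$ have degree at most $2^{k-1}$ in $z$. So $h\coloneqq\theta(z)$ is a polynomial automorphism over $\C[[u]]$. Let $f^\tau$ be obtained by applying $\tau$ to the coefficients of $f$. Then
\[
h\circ f=\sigma\tilde\tau(z)=\tilde\tau\sigma(z)=\theta(f^\tau)=f^\tau\circ h .
\]

The point $f^\tau$ lies on $B$, and the $\tau(t_j)=t_j+u_j$ are algebraically independent over $\C$. So $f^\tau$ is a generic point of the irreducible variety $B_\C$. The points of $B_\C$ that are conjugate to $f$ by an automorphism $h$ with $\deg h^{\pm1}\leq2^{k-1}$ form a constructible set. This set contains the generic point, hence a dense open subset.
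\end{proof}

\begin{thm}\label{field of definition}
A regular automorphism $f$ is conjugate in $\Aut(\C^k)$ to a regular automorphism defined over the algebraic closure of $L_f$.
\end{thm}
\begin{proof}
Apply Proposition~\ref{generic triviality} with $L=\overline{L_f}$. The set $B(L)$ is Zariski dense in $B_\C$.
\end{proof}

\begin{thm}\label{finiteness}
Let $k,d\geq2$, and let $S_1,S_2,\dots$ be finite subsets of $\C$. The regular automorphisms $g$ of $\C^k$ of degree $d$ with $\Tr_n(g)\subseteq S_n$ for all $n$ lie in finitely many conjugacy classes of $\Aut(\C^k)$.
\end{thm}
\begin{proof}
By Theorem~\ref{DS}(1) there are finitely many possibilities for $\deg g^{-1}$, so we may work in one variety $\mathcal R$. The condition $\Tr_n(g)\subseteq S_n$ is constructible. It is also closed in the complex topology, because the fixed points of $g^n$ are isolated and hence persist under perturbation. So the maps in question form a Zariski closed subset $I\subseteq\mathcal R$.

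By Noetherian induction, it suffices to show that every irreducible closed subset $B\subseteq I$ has a dense open subset contained in one conjugacy class. Choose a countable algebraically closed field $L$ that contains all the $S_n$ and over which $B$ is defined. Let $f\in B(\C)$ be generic over $L$. If $f^nx=x$, then the traces of all powers of $Df^n(x)$ lie in $L$, and so do its eigenvalues. Proposition~\ref{generic triviality} provides the required open subset.
\end{proof}

\end{document}
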